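\documentclass[preprint,11pt,numbers,nopreprintline]{elsarticle}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools,microtype}
\usepackage[hidelinks]{hyperref}
\journal{}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\newcommand{\Pp}{\mathbb P}
\newcommand{\Ee}{\mathbb E}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Dd}{\mathcal D}
\newcommand{\Kk}{\mathcal K}
\newcommand{\Rr}{\mathcal R}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Px}{\mathsf P_x}
\newcommand{\Qx}{\mathsf Q_x}
\newcommand{\dto}{\xrightarrow{d}}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}
\begin{frontmatter}
\title{How does the spectral gap of a sparse random graph fluctuate?}
\author{Claude}
\date{Autonomous unpublished manuscript}

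\begin{abstract}
What is the limit law of the smallest positive Laplacian eigenvalue $\lambda_1$ of the Erd\H os--R\'enyi graph $G(n,c/n)$? For every fixed $c>1$, we prove that $\kappa/\sqrt{\lambda_1}-\log n+\log\log n$ converges to a shifted Gumbel variable, where $\kappa=\kappa(c)$ is an explicit integral. The lowest eigenvalues converge jointly to a Poisson process, and their eigenvectors localize on distinct pendant trees. Behind these limits is an asymptotic equivalent for the Lifshitz tail: as $E\downarrow0$, the limiting proportion of eigenvalues in $(0,E]$ is asymptotic to $\Lambda_c\sqrt E\,e^{-\kappa/\sqrt E}$, with $\Lambda_c$ expressed through the resistance of a Galton--Watson tree. For $c<1$, this proportion is asymptotic to $3(2\pi^2c)^{-1}E\,e^{-2\kappa/\sqrt E}$, and the lowest eigenvalues again have Poisson statistics. The proof uses an exponential tilt that moves continuously from the cost of a large tree to the cost of a tall one.
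\end{abstract}
\end{frontmatter}

\section{Introduction}

Diffusion on a sparse random graph is fast through most of the vertices and slow in a few long, poorly connected branches. The slowest rate of decay is the smallest positive eigenvalue of the graph Laplacian. It is an extreme value: among many small trees, it selects the one that is hardest to leave. Height and size both make a tree hard to leave, and they are rare at different exponential rates.

We study the lowest eigenvalues of the Erd\H os--R\'enyi graph $G(n,c/n)$ for fixed $c\ne1$. We determine their joint limit law, and we find the density of states near zero up to a factor $1+o(1)$.

The order of the spectral gap is known from work on mixing. For $c>1$, Fountoulakis and Reed~\cite{FR} and Benjamini, Kozma and Wormald~\cite{BKW} show that random walk on the giant component mixes in time of order $(\log n)^2$; their bounds give a gap of order $(\log n)^{-2}$. Berestycki et al.~\cite{BLPS} prove that mixing from a typical vertex takes only logarithmic time. When the mean degree is of order $\log n$, Ducatez and Rivier~\cite{DR} trace the gap to a pendant path of bounded length. The extreme eigenvalues of the adjacency matrix arise instead from vertices of high degree. For these, Alt, Ducatez and Knowles~\cite{ADK} prove Poisson statistics and localization when the mean degree grows slowly, and Hiesmayr and McKenzie~\cite{HM} treat constant mean degree.

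The density of small eigenvalues has a separate history. Bray and Rodgers~\cite{BR} predict a Lifshitz tail of the form $\exp(-g/\sqrt E)$ by the replica method. For $c<1$, Khorunzhiy, Kirsch and M\"uller~\cite{KKM} prove upper and lower bounds of this form with different constants; see also~\cite{BAHZ}. They leave open what happens for larger $c$. Heydenreich, M\"uller and Terveer~\cite{HMT} establish the Lifshitz tail for $c>1$ through return probabilities on Galton--Watson trees. These results determine the order of the logarithm of the tail. A limit law for the gap depends on the tail itself, including its power of $E$ and its multiplicative constant.

Let $\sigma$ be the limiting eigenvalue distribution. We show that, as $E\downarrow0$,
\[
 \sigma((0,E])\sim
 \begin{cases}
  \Lambda_c\sqrt E\,e^{-\kappa/\sqrt E},&c>1,\\[3pt]
  \dfrac{3}{2\pi^2c}\,E\,e^{-2\kappa/\sqrt E},&c<1.
 \end{cases}
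\]
For $c>1$, the spectral gap $\lambda_1$ satisfies
\[
 \Pp\left(\frac{\kappa}{\sqrt{\lambda_1}}\le
 \log n-\log\log n+\log(\kappa\Lambda_c)+z\right)
 \longrightarrow\exp(-e^{-z}).
\]
The lowest eigenvalues have Poisson statistics in both phases. In the supercritical phase, each of their eigenvectors concentrates on its own pendant tree.

The contrast between two costs comes from Wu's analysis of drawdowns~\cite{Wu}. There, the depth and duration of an excursion have different exponential costs, a change of measure describes the excursion selected by depth, and exceedance counts determine the extremes of a sample. For a tree, the corresponding quantities are height and size. A small eigenvalue depends on both, so we use a tilt that varies along the tree: it equals the size rate at the tip and vanishes at the point of attachment, where only the height cost remains. Our identification of the eigenvectors resembles Wu's comparison of approximation errors with gaps between order statistics.

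Several other ideas have earlier sources. The recursion we follow is a tree version of the phase method for disordered chains~\cite{Schmidt}. Our test function is a WKB approximation, controlled by a Lyapunov inequality as in state-dependent importance sampling~\cite{BG}. Its normalization comes from Janson's work on the Wiener index~\cite{Janson,JC} and from the known Stokes constant of the first Painlev\'e equation~\cite{Kapaev}. The treatment of sets with small boundary is related to Vir\'ag's isolated cores~\cite{Virag} and to the first moment bounds in~\cite{FR}.

Section~\ref{sec:model} introduces the tree recursion. Section~\ref{sec:results} states the two limit theorems and discusses their constants. Section~\ref{sec:tree} proves the sharp estimate for one tree, and Section~\ref{sec:graph} transfers it to the random graph. Section~\ref{sec:loc} deduces localization.

\section{Model and pendant trees}\label{sec:model}

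\subsection{Small eigenvalues}
Fix $c\in(0,\infty)\setminus\{1\}$ and let $G=G(n,c/n)$. Its Laplacian is the matrix of the quadratic form
\[
 \Dd(f)=\sum_{\text{edges }yz}(f(y)-f(z))^2.
\]
Let $\lambda_1\le\lambda_2\le\cdots$ be its \emph{positive} eigenvalues, and let $\Nc(E)$ count those in $(0,E]$. The expected empirical distribution of all $n$ eigenvalues converges weakly to a probability measure $\sigma$ \cite[Lemma~2.3]{KKM}. Throughout, we write
\[
 E=\eps^2,\qquad N=1/\eps,
\]
and $C,c'$ denote positive constants that may depend on $c$ and change from line to line.

For a connected vertex set $S$ with nonempty edge boundary $\partial S$, let $\Gamma(S)$ be the supremum of $\|f\|^2/\Dd(f)$ over nonzero $f$ supported in $S$. Cauchy--Schwarz along a path to the boundary gives $f(y)^2\le|S|\Dd(f)$, so $\Gamma(S)\le|S|^2$. A \emph{pendant tree} is an induced tree with exactly one boundary edge.

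\subsection{Tree recursion and weights}
A rooted tree $t$ is finite and unordered. We regard it as attached by an edge from its root to an outside vertex $\rho$. The \emph{fringe subtree} $t_y$ consists of $y$ and its descendants. Let $\Dd_t$ be the energy of the edges of $t$ and the edge to $\rho$, and put
\[
 q_t(f)=\Dd_t(f)-E\sum_{y\in t}f(y)^2.
\]
With $f(\rho)=0$, the matrix of $\Dd_t$ has inverse $\mathcal G_t(y,z)=\#\{v:y,z\in t_v\}$. Thus $\Gamma(t)=\|\mathcal G_t\|$. Set
\[
 W(t)=\langle\ind,\mathcal G_t\ind\rangle=\sum_{y\in t}|t_y|^2\le|t|^3.
\]
If $t_1,t_2,\ldots$ are the subtrees at the children of the root, define
\begin{equation}\label{eq:rec}
 x(t)=\begin{cases}
  \bigl(E+\sum_i1/x(t_i)\bigr)^{-1}-1,&\text{if every }x(t_i)>0,\\
  \min_ix(t_i)-1,&\text{otherwise}.
 \end{cases}
\end{equation}
In both cases $x(t)\le x(t_i)-1$. Put $Y(t)=1/(Ex(t))$ if $x(t)>0$, and $Y(t)=\infty$ otherwise.

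\begin{lemma}\label{lem:rec}
We have $x(t)>0$ if and only if $\Gamma(t)<N^2$, and then
$\min\{q_t(f):f(\rho)=1\}=-1/x(t)$. With $k=|t|$, we always have $Y(t)\ge k$. If $k<N$, then
\begin{equation}\label{eq:YW}
 EW(t)\le Y(t)-k\le\frac{EW(t)}{1-Ek^2},\qquad Y(t)\le\frac{k}{1-Ek^2}.
\end{equation}
\end{lemma}
\begin{proof}
The condition $\Gamma(t)<N^2$ says that $q_t$ is positive definite on $\{f(\rho)=0\}$. By induction, this requires every $x(t_i)>0$. Minimizing over the subtrees then leaves $(f(o)-f(\rho))^2-f(o)^2/(1+x(t))$, where $o$ is the root. This gives the first two claims. Minimizing $q_t(1+f)$ directly over $f$ with $f(\rho)=0$ gives
$Y=k+E\langle\ind,\mathcal G_t(I-E\mathcal G_t)^{-1}\ind\rangle$.
The remaining claims follow from $0\le\mathcal G_t\le k^2I$.
\end{proof}

For $r>0$, the inequality $x(t)\le r$ therefore holds exactly when
\begin{equation}\label{eq:resistor}
 q_t(f)+f(\rho)^2/r\le0\quad\text{for some }f\ne0.
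\end{equation}
In words, $t$ has an eigenvalue at most $E$ when $\rho$ is grounded through a resistance $r$. Call $t$ an \emph{$s$-seed} if $\Gamma(t)\ge s^2$ and no proper fringe subtree has this property. The $N$-seeds are the trees with $-1<x(t)\le0$.

Put $\beta=c-1-\log c>0$. For $\theta\le\beta$, define $a(\theta)\ge0$, $\alpha$ and $c_*$ by
\begin{equation}\label{eq:a}
 e^{-a(\theta)}-1+a(\theta)=\beta-\theta,\qquad
 \alpha=a(0),\qquad c_*=e^{-\alpha}.
\end{equation}
Then $c_*<1$ and $c_*e^{-c_*}=ce^{-c}$. Give a rooted tree the weight $\nu(t)=(ce^{-c})^{|t|}/|\Aut t|$. Cayley's formula gives
\begin{equation}\label{eq:borel}
 \nu(|t|=k)=\frac{k^{k-1}e^{-k}}{k!}e^{-\beta k}
 \sim\frac{e^{-\beta k}}{\sqrt{2\pi k^3}},\qquad
 \nu[e^{\theta|t|}]=e^{-a(\theta)}.
\end{equation}
The measure $\nu/c_*$ is the law of a Poisson$(c_*)$ Galton--Watson tree. The subtrees at its root form a Poisson process $\Pi$ of intensity $\nu$. By Mecke's formula, when trees are counted with marked paths, each vertex of these paths contributes a factor $c_*$ and carries an independent copy of $\Pi$. Thus $\alpha$ is the cost of height and $\beta$ is the cost of size.

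\section{Two laws at the spectral edge}\label{sec:results}

Define
\[
 \kappa=\int_0^\beta\sqrt{\frac{a(\theta)}{\theta}}\,d\theta,
 \qquad
 p=\begin{cases}1,&c>1,\\2,&c<1.\end{cases}
\]

\subsection{Density of states}
For $c>1$, consider a Poisson$(c)$ Galton--Watson tree with unit edge resistances. Let $\Cc$ be the event that at least two children of the root have infinitely many descendants, and let $\Rr$ be the effective resistance from the root to infinity. Set
\[
 \Lambda_c=\frac{\sqrt3}{\pi\sqrt{\alpha c_*}}\,\Ee[e^{\alpha\Rr};\Cc]\quad(c>1),
 \qquad
 \Lambda_c=\frac3{2\pi^2c}\quad(c<1).
\]
The expectation is finite by Lemma~\ref{lem:resistance}.

\begin{theorem}[Exact Lifshitz tail]\label{thm:tail}
For every $c\ne1$, as $E\downarrow0$,
\[
 \sigma((0,E])\sim\Lambda_cE^{p/2}\exp\bigl(-p\kappa/\sqrt E\bigr).
\]
\end{theorem}

The integer $p$ counts the rare trees needed for one eigenvalue. In a finite component, two such trees carry the two signs of the eigenvector. A giant component can replace one of them, and it then acts as a resistor.

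\subsection{Extreme eigenvalues}
Let $\Xi_1<\Xi_2<\cdots$ be the points of a Poisson process of unit intensity on $(0,\infty)$.

\begin{theorem}[Poisson statistics]\label{thm:poisson}
For $c\ne1$, put $b_n=\log n-p\log\log n+\log(\Lambda_c(p\kappa)^p)$. For every fixed $k$,
\[
 \left(\frac{p\kappa}{\sqrt{\lambda_j}}-b_n\right)_{j=1}^k
 \dto(-\log\Xi_j)_{j=1}^k.
\]
In particular, $p\kappa/\sqrt{\lambda_1}-b_n$ has a standard Gumbel limit. For $c>1$, these $k$ eigenvalues belong to the giant component with probability tending to one.
\end{theorem}

The lowest eigenvalues thus fluctuate on the scale $(\log n)^{-3}$. Although heights and sizes are integers, the convergence holds along the full sequence, with no periodic correction.

\subsection{Examples}

\paragraph{Example 1 (The replica prediction).}
The constant predicted in~\cite{BR}, as recorded in \cite[(2.11)]{KKM}, is $g=\alpha\sqrt{1-c_*}$ in both phases. The function $a$ is concave, so $\alpha(1-\theta/\beta)\le a(\theta)<\alpha$ for $0<\theta\le\beta$. Hence
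\begin{equation}\label{eq:kappa}
 \tfrac\pi2\sqrt{\alpha\beta}\le\kappa<2\sqrt{\alpha\beta}.
\end{equation}
Since $\beta=\int_0^\alpha(1-e^{-s})\,ds\ge\alpha(1-c_*)/2$, we obtain $\kappa\ge\pi g/\sqrt8>g$. The true tail is smaller than predicted for every $c\ne1$.

\paragraph{Example 2 (Mean degree close to one).}
As $c\to1$, we have $\alpha\sim|c-1|$ and $\theta\sim(\alpha^2-a^2)/2$, uniformly for $0\le a<\alpha$. Changing the integration variable to $a$ gives
\[
 \kappa\sim\sqrt2\,|c-1|^{3/2}\int_0^1\frac{s^{3/2}}{\sqrt{1-s^2}}\,ds.
\]

\section{Proofs for a single tree}\label{sec:tree}

This section proves the following estimate. We first study trees of a given size, then construct an almost harmonic function for \eqref{eq:rec}, and finally evaluate it at the two ends of the tree.

\begin{proposition}\label{prop:tree}
Put $\vartheta=\sqrt3\,\pi^{-1}(\alpha c_*)^{-1/2}\eps e^{-\kappa/\eps}$. For each fixed $r\in\mathbb R$,
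\[
 \nu(x(t)\le r)\sim e^{\alpha r}\vartheta\qquad(\eps\downarrow0).
\]
Moreover, $\nu(x(t)\le r)\le Ce^{\alpha r}\vartheta$ for all small $\eps$ and all $0\le r\le N$.
\end{proposition}

\subsection{Trees of a given size}
Let $\Pp_k$ be $\nu$ conditioned on $|t|=k$. It is the law of the shape of a uniform rooted labelled tree, and of a Poisson$(1)$ Galton--Watson tree conditioned on its size.

\begin{lemma}\label{lem:wiener}
For $s\ge0$ and $k\ge1$, we have $\Ee_k\exp(sW/k^{5/2})\le Ce^{2s^2/5}$. As $k\to\infty$, this expectation converges locally uniformly to a function $\Psi(s)$, and
\begin{equation}\label{eq:Psi}
 \Psi(s)\sim\sqrt{6/\pi}\;s\,e^{s^2/10}\qquad(s\to\infty).
\end{equation}
\end{lemma}
\begin{proof}
The vertices with $|t_y|>k/2$ form a path from the root; let $H_1$ be their number. Let $H_2$ be the number of vertices on the path from the root to a uniform vertex. Since $|t_y|^2\le\frac k2|t_y|+\frac{k^2}2\ind_{\{|t_y|>k/2\}}$,
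\[
 W\le\tfrac12k^2\bigl(H_1+\Ee[H_2\mid t]\bigr).
\]
The classical distance formula~\cite{MM} gives $\Pp_k(H_2>j)=\prod_{i\le j}(1-i/k)\le e^{-j^2/2k}$.

Let $T_1,T_2,\ldots$ be the sizes of independent Poisson$(1)$ trees. Counting vertices in generation $j$ whose subtree has size $k-i>k/2$ gives
\[
 \Pp_k(H_1>j)=\sum_{i<k/2}\Pp(T_1+\dots+T_j=i)\frac{\Pp(T_1=k-i)}{\Pp(T_1=k)}
 \le Ce^{-j^2/k}.
\]
Here the ratio is bounded, and we used Chernoff's inequality with $\Ee e^{-z^2T_1/2}\le e^{-z}$ and $z=2j/k$; this Laplace bound follows from \eqref{eq:a} and \eqref{eq:borel}. Cauchy--Schwarz and Jensen's inequality now give
$\Ee_k\exp(sW/k^{5/2})\le C\exp(3s^2/8+2s)$, which proves the first claim.

Janson~\cite{Janson} shows that $W/k^{5/2}$ converges in law to a variable $\eta$ with the following moments (see also~\cite{JC}):
\[
 \frac{\Ee\eta^j}{j!}=\frac{\sqrt\pi\,a_j}{2^{(7j-4)/2}\,\Gamma((5j-1)/2)},\qquad
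 a_j=2(5j-4)(5j-6)a_{j-1}+\sum_{i=1}^{j-1}a_ia_{j-i}.
\]
Here $a_1=1$, and within this proof $\Gamma$ is Euler's function. Our uniform bound gives convergence to $\Psi(s)=\Ee e^{s\eta}$.

The numbers $u_0=1$ and $u_j=-2a_j/96^j$ satisfy
\[
 u_j=\frac{25(j-1)^2-1}{48}u_{j-1}-\frac12\sum_{i=1}^{j-1}u_iu_{j-i}.
\]
They are the coefficients of the formal solution $z^{1/2}\sum_ju_jz^{-5j/2}$ of the Painlev\'e equation $u^2-u''/6=z$. By \cite{Kapaev,GIKM},
\[
 u_j\sim-\frac{3^{1/4}}{2\pi^{3/2}}\Bigl(\frac{8\sqrt3}5\Bigr)^{1/2-2j}\Gamma(2j-\tfrac12).
\]
Stirling's formula gives $a_j\sim\sqrt{15}\,(20\pi^2)^{-1}50^j((j-1)!)^2$, and then
\[
 \frac{\Ee\eta^j}{j!}\sim\frac{\sqrt{30}}{2\pi}\Bigl(\frac e{5j}\Bigr)^{j/2}.
\]
By Laplace's method around $j=s^2/5$, we have $\sum_{j\ge1}(es^2/5j)^{j/2}\sim2s\sqrt{\pi/5}\,e^{s^2/10}$. This proves \eqref{eq:Psi}.
\end{proof}

\subsection{A tilt that varies along the tree}
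Call a child with the smallest value of $x$ the \emph{leading} child, breaking ties uniformly at random. We follow the path of leading children from its tip towards $\rho$. By Mecke's formula, one step has the kernel
\[
 \Kk\varphi(x)=c_*\Ee[\chi_x\varphi(x')].
\]
Here $x'$ is the value \eqref{eq:rec} at a root whose subtrees are one tree of value $x$ and the members of $\Pi$. The factor $\chi_x$ is the probability, given $\Pi$, that the first of these trees is leading.

Let $\mu$ be the image of $\nu$ under $x$. Let $\mu^z$ be the part of $\mu$ that comes from trees with $Y\ge z$ whose proper fringe subtrees all have $Y<z$. It is supported on $x>-1$, and
\begin{equation}\label{eq:renewal}
 \mu|_{\{Y\ge z\}}=\sum_{j\ge0}\mu^z\Kk^j,\qquad
 \nu(Y\ge z)\le\frac{\mu^z(1)}{1-c_*}.
\end{equation}
We also describe a state by $\xi=\eps x$ and, when $x>0$, by $w=1/\xi=\eps Y$. For $x>0$ and $\chi_x>0$, the step is
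\begin{equation}\label{eq:step}
 \xi'=\frac1{w+\eps B}-\eps,\qquad B=1+\sum_{t\in\Pi}Y(t).
\end{equation}

Define the tilt $\theta=\theta(w)\in(0,\beta)$ by $a(\theta)=\theta w^2$. It decreases from $\beta$ to $0$ as $w$ increases. Regard $a$ and the following quantities as functions of $w$:
\[
 m=-\frac{da}{d\theta}=\frac1{1-e^{-a}},\qquad v=\frac{dm}{d\theta},\qquad
 K=\int_0^w\theta(s)\,ds,\qquad A=\frac{e^{-a/2}}{\sqrt{\theta m+a}}.
\]
Primes on these functions denote derivatives in $w$. The function $K$ is strictly concave. Integrating the inverse function of $\theta$ shows that $K(\infty)=\kappa$.

By the implicit function theorem, $\theta$ and $A/w$ are smooth functions of $w^2$ near zero, with
\begin{equation}\label{eq:smallw}
 \theta=\beta-\tfrac12\beta^2w^4+O(w^6),\qquad A\sim w,\qquad m\sim(\beta w^2)^{-1}.
\end{equation}
Similarly, $\theta,a,m,v$ and $A$ are smooth functions of $\xi^2$ near $\xi=0$, where $A=\sqrt{c_*/\alpha}$. Also $K=\kappa-\int_0^\xi a\,d\xi$. We use these formulas for negative $\xi$ too, and set
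\[
 h(x)=Ae^{K/\eps}\qquad(x>-1).
\]

Put $u=\min(w,1)$ and $b=w^2(a/2+\log A)'$. The two expansions show that $b$ is bounded and Lipschitz in $w$, and that
\begin{equation}\label{eq:derivs}
 \begin{gathered}
 A\asymp u,\quad m\asymp u^{-2},\quad\beta-\theta\asymp u^4,\quad
 \theta'=O(u^3),\quad\theta''=O(u^2),\\
 (a+\log A)'=O(u^{-1}),\qquad(a+\log A)''=O(u^{-2}).
 \end{gathered}
\end{equation}
The second derivatives of $a$ and $\log A$ in $\xi$ are bounded. Hence, uniformly in $\hat w>0$, the state with $\xi'=1/\hat w-\eps$ satisfies
\begin{equation}\label{eq:half}
 \log h(x')=K(\hat w)/\eps+\log A(\hat w)+a(\hat w)+\eps b(\hat w)+O(\eps^2).
\end{equation}
Since $a'=-m\theta'$ and $\theta m+a=\theta(m+w^2)$, we have $(\log A)'=-a'/2-v\theta'/(2m+2w^2)$. This gives the identity for which $A$ was chosen:
\begin{equation}\label{eq:transport}
 \tfrac12\theta'(v+m^2)+(a+\log A)'m+b=0.
\end{equation}

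Fix $L\ge1$ and put
\[
 y_0=L\eps^{-4/5},\qquad \tau=\eps u^{-5},\qquad\Delta=\tau^2u^2=\eps^2u^{-8}.
\]
In the rest of this section, $\eps$ is small in terms of $L$, and constants do not depend on $L$ unless written $C_L$. At states with $Y\ge y_0$ we have $\tau\le L^{-5}$.

\begin{lemma}\label{lem:side}
There is $\delta>0$ with the following property. Let $y_0\le y<N^2$, and evaluate $\theta,u,\Delta$ at $w=\eps y$. If $w>\delta$, assume that
\begin{equation}\label{eq:hyp}
 \nu(Y\ge z)\le N^2e^{-K(\eps z)/\eps}\qquad(y_0\le z\le y).
\end{equation}
Then, for integers $0\le j\le12$,
\[
 \nu[Y^je^{\theta Y};Y\le y]=\nu[|t|^je^{\theta|t|}]+O(\Delta u^{-4j}),
\]
and the same holds with $Y<y$. For $j\ge1$, both sides are $O(u^{2-4j})$.
\end{lemma}
\begin{proof}
Write $k=|t|$. By \eqref{eq:borel} and \eqref{eq:derivs}, $\nu[k^je^{\theta k}]=O(u^{2-4j})$ for each $j\ge1$.

Suppose that $w\le\delta$. If $k\le y$, then \eqref{eq:YW} gives $Y\le2k$ and $Y-k\le EW/(1-\delta^2)$. Put $s=\theta Ek^{5/2}/(1-\delta^2)$. The mean value theorem and Lemma~\ref{lem:wiener} at $s+1$ give
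\[
 \Ee_k[Y^je^{\theta Y}-k^je^{\theta k}]\le CEk^{j+5/2}e^{\theta k+0.41s^2}.
\]
For small $\delta$, \eqref{eq:smallw} and $k\le y$ imply $0.41s^2\le0.9(\beta-\theta)k$. The total error from these trees is at most $CE\sum_kk^{j+1}e^{-c'u^4k}=O(\Delta u^{-4j})$. A tree with $Y\ge y$ has $k>y/2$. Such trees contribute at most $4y^{-2}\nu[k^{j+2}e^{\theta k}]=O(\Delta u^{-4j})$ to the right side.

Suppose that $w>\delta$. Choose $\delta'<\delta/2$ with $\theta(\delta)/(1-\delta'^2)<\beta$. Trees with $k\le\delta'N$ have $Y\le k/(1-\delta'^2)<y$ and $Y-k\le2Ek^3$, so they give an error $O(E)$. Larger trees contribute $O(e^{-c'N})$ to the right side. On the left side, group them by $z=\lfloor Y\rfloor$, and use $\theta\le\theta(\eps z)$ and \eqref{eq:hyp}. Their contribution is at most
\[
 N^C\exp\Bigl(-N\inf_{s\ge\delta'/2}\{K(s)-s\theta(s)\}\Bigr).
\]
The infimum is positive by strict concavity.
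\end{proof}

\begin{lemma}\label{lem:entrance}
The quantity $J=\mu^{y_0}(h)$ is at most $C_L$. If $8y_0\le y_1\le N$, then
\[
 \mu^{y_0}(h;Y\ge y_1)\le C_L\,\eps y_0/y_1.
\]
\end{lemma}
\begin{proof}
In a tree counted by $\mu^{y_0}$, the subtrees at the root have values $Y_i<y_0$. Put $B=1+\sum_iY_i$, $w_0=\eps y_0$ and $\theta_0=\theta(w_0)$. Concavity and \eqref{eq:smallw} give $K(\eps B)/\eps\le\theta_0B+CL^5$. By \eqref{eq:half}, the value of $h$ at the root is at most $C_L\min(\eps B,1)e^{\theta_0B}$.

Weight the law of $\Pi$ by $e^{\theta_0B}\ind_{\{\text{all }Y_i<y_0\}}$. By Lemma~\ref{lem:side}, the result is a bounded multiple of the Poisson law with intensity $e^{\theta_0Y}\ind_{\{Y<y_0\}}\nu$. This proves $J\le C_L$. Under that Poisson law, $\sum_{i\ne j}Y_iY_j$ has mean $O(w_0^{-4})=O(y_0)$. If the root has $Y\ge y_1$, then $B-1\ge y_1/4\ge2y_0$, and
\[
 \sum_{i\ne j}Y_iY_j\ge(B-1)(B-1-y_0)\ge By_1/16.
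\]
The second claim follows.
\end{proof}

Let $D$ be the set of values $x(t)$ with $y_0\le Y(t)<N^2$. It is finite because $|t|\le Y(t)$. For $x\in D$ and a function $F$ of the step, put
\[
 \Px F=c_*\Ee[\chi_xh(x')F]/h(x).
\]
A function of the state is evaluated at $x'$ in this notation. For $y_0\le z\le N^2$ and bounded $\varphi$,
\begin{equation}\label{eq:balance}
 \mu^z(h\varphi)-\mu^{y_0}(h\varphi)
 =\int_{\{y_0\le Y<z\}}h(x)\bigl(\Px\varphi-\varphi(x)\bigr)\,\mu(dx).
\end{equation}
To see this, consider the trees with $Y\ge y_0$ whose subtrees at the root all have $Y<z$. Classify them first by their own value and then by that of the leading child.

\begin{lemma}\label{lem:step}
Let $L$ be large, and put $\psi=\eps(\xi^5+\xi+2\eps)$. For all $x\in D$,
\begin{gather*}
 \Px1=1+O(\Delta),\qquad \Px\psi\le\psi(x)-c'\Delta,\\
 \Px B=m+O(\tau u^{-2}),\qquad\Px B^2=v+m^2+O(\tau u^{-6}),
\end{gather*}
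and $\Px B^j=O(u^{2-4j})$ for $1\le j\le6$.
\end{lemma}
\begin{proof}
Let $y=1/(Ex)$, and assume \eqref{eq:hyp} for the moment. Define $\Qx F=c_*e^a\Ee[\chi_xe^{\theta B}F]$. The factor $\chi_x$ lies between the indicators that all members of $\Pi$ have $Y<y$ and that all have $Y\le y$. Replace it by either indicator, and let $g_j$ be the corresponding truncated moments in Lemma~\ref{lem:side}. The resulting measure has mass $\exp(g_0-e^{-a})$. After normalization, $B-1$ is compound Poisson with cumulants $g_j$. Since $\nu[|t|e^{\theta|t|}]=m-1$ and $\nu[|t|^2e^{\theta|t|}]=v$, we obtain
\begin{equation}\label{eq:Q}
 \begin{gathered}
 \Qx1=1+O(\Delta),\qquad\Qx B=m+O(\Delta u^{-4}),\qquad
 \Qx B^2=v+m^2+O(\Delta u^{-8}),\\
 \Qx\hat B^j=O(u^2)\quad(1\le j\le12),\qquad\text{where }\hat B=u^4B.
 \end{gathered}
\end{equation}

Now $\Px F=\Qx(e^VF)$, with $V=\log h(x')-\log h(x)-\theta B-a$. Apply \eqref{eq:half} at $\hat w=w+\eps B$ and expand around $w$. By \eqref{eq:derivs} and $B\ge1$, we get $V=V_1+V_2$, where
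\begin{align*}
 V_1&=\eps\bigl[\tfrac12\theta'B^2+(a+\log A)'B+b\bigr]=O\bigl(\tau(\hat B+\hat B^2)\bigr),\\
 |V_2|&\le C\eps^2\bigl[(u+\eps B)^2B^3+u^{-2}B^2\bigr]\le C\tau^2(\hat B^2+\hat B^5).
\end{align*}
Concavity of $K$ and $A\asymp u$ give $e^V\le C(1+\tau\hat B)$. Therefore
\[
 |e^V-1|\le C\tau(\hat B+\hat B^6),\qquad
 |e^V-1-V_1|\le C\tau^2(\hat B^2+\hat B^{11}).
\]
The first bound and \eqref{eq:Q} give the moment estimates. The second gives $\Px1=1+O(\Delta)$, because $\Qx V_1=O(\Delta)$ by \eqref{eq:transport}.

On states with $Y\ge y_0$ and $x>-1$, we have $0\le\psi\le2L^{-5}$. Each step decreases $\psi$ by at least $\eps^2$. If $w\le1$, it also decreases $\psi$ by at least
\[
 \eps\bigl(w^{-5}-(w+\eps B)^{-5}\bigr)\ge5\eps^2w^{-6}B-15\eps^3w^{-7}B^2,
\]
whose $\Px$-integral is $\Delta(5mu^2+O(\tau))$. Thus $\Px\psi\le\psi(x)(1+C\Delta)-c'\Delta$ for large $L$. Increasing $L$ proves the claim about $\psi$.

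It remains to verify \eqref{eq:hyp}. Use induction over $D$ in increasing order of $Y$, and suppose the lemma holds at all states with $Y<y$. At these states $\varphi=1+C_1\psi$ satisfies $\Px\varphi\le\varphi(x)$, for a fixed constant $C_1$. By \eqref{eq:balance}, $\mu^z(h)\le CJ\le C_L$ for $y_0\le z\le y$. On the support of $\mu^z$ we have $h\ge c'\eps e^{K(\eps z)/\eps}$. Hence \eqref{eq:renewal} gives $\nu(Y\ge z)\le C_LNe^{-K(\eps z)/\eps}$. This implies \eqref{eq:hyp} once $N\ge C_L$, with no change of constants during the induction.
\end{proof}

\subsection{The two ends of the tree}

\begin{proof}[Proof of Proposition~\ref{prop:tree}]
For $1\le r\le N$, write $\mu_r=\mu^{N^2/r}$ for the entrance measure into $\{x\le r\}$. It does not depend on $L$. Taking $\varphi=\psi$ and then $\varphi=1$ in \eqref{eq:balance} gives
\begin{equation}\label{eq:conserved}
 \int_Dh\Delta\,d\mu\le CL^{-5}J,\qquad \mu_r(h)=J\bigl(1+O(L^{-5})\bigr).
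\end{equation}

We first evaluate $J$ near the tip. Fix a smooth nonincreasing function $\phi$ equal to one on $[0,1]$ and zero on $[2,\infty)$. Let $L_1\ge8L$ and $w_1=L_1\eps^{1/5}$. Put $\varphi=\phi(w/w_1)$, with $\varphi=0$ for $x\le0$. For $w\ge2w_1$, both $\varphi(x)$ and $\varphi(x')$ vanish. For $w<2w_1$, \eqref{eq:step} gives
\[
 \varphi(x')=\varphi(x)+\frac{\eps B}{w_1}\phi'(w/w_1)+O\bigl(\eps^2B^2/w_1^2+\eps w_1\bigr).
\]
By Lemma~\ref{lem:step}, for $\eps$ small in terms of $L_1$,
$\Px\varphi-\varphi(x)=\eps m\phi'(w/w_1)/w_1+O(\Delta)$.
Using \eqref{eq:balance}, \eqref{eq:conserved} and Lemma~\ref{lem:entrance}, we obtain
\[
 J\bigl(1+O(L^{-5})\bigr)=I+O(C_L\eps/L_1),\qquad
 I=-\frac\eps{w_1}\int hm\,\phi'(w/w_1)\,d\mu.
\]

The trees contributing to $I$ have size $k=\ell\eps^{-4/5}$ with $L_1-o(1)\le\ell\le2L_1$. By \eqref{eq:YW} and \eqref{eq:smallw}, uniformly over these trees,
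\[
 hm=\frac{1+o(1)}{\beta\ell\eps^{1/5}}
 \exp\Bigl(\beta k+(1+o(1))\frac{sW}{k^{5/2}}-\frac{s^2}{10}\Bigr),
 \qquad s=\beta\ell^{5/2}.
\]
Summing over $k$ with \eqref{eq:borel} and Lemma~\ref{lem:wiener} gives
\[
 \lim_{\eps\downarrow0}\frac I\eps
 =\int_{L_1}^{2L_1}\frac{\Psi(s)e^{-s^2/10}}{\sqrt{2\pi}\,s}\,
 \frac{-\phi'(\ell/L_1)}{L_1}\,d\ell.
\]
By \eqref{eq:Psi}, this tends to $\sqrt3/\pi$ as $L_1\to\infty$. Letting $L\to\infty$ afterwards proves
\begin{equation}\label{eq:flux}
 \mu_r(h)\sim\frac{\sqrt3}\pi\,\eps,\qquad\text{uniformly for }1\le r\le N.
\end{equation}
On the support of $\mu_r$ we have $h\ge c'e^{\kappa/\eps-\alpha r}$. Together with \eqref{eq:renewal}, this proves the uniform bound in the proposition.

Now fix $r\ge1$ and a large $L$, so that $J=O(\eps)$. We show that $h\mu_r$ is asymptotically uniform on $[r-1,r]$. First, uniformly on $D$,
\begin{equation}\label{eq:jump}
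 \Px(B\ge N)\le C\eps^3u^{-10}=o(\Delta).
\end{equation}
For fixed $\delta>0$, a step from $x>r$ to $x'<r-1-\delta$ requires $B\ge N$ when $\eps$ is small. By \eqref{eq:balance}, \eqref{eq:conserved} and Lemma~\ref{lem:entrance} with $y_1=N$, it follows that $\mu_r(h;x<r-1-\delta)=o(\eps)$.

Next fix $q\in2\pi\mathbb Z\setminus\{0\}$. Put $\xi_0=\eps^{1/6}$, and let $v_0>0$ be the value of $v$ at $\theta=0$. Define
\[
 g(\xi)=\frac{iq}{1+m\xi^2}-\frac{q^2v_0\xi^4}2,\qquad
 F(x)=\ind_{\{\xi\le\xi_0\}}\exp\Bigl(\frac1\eps\int_0^\xi g\Bigr).
\]
Then $|F|\le2$ for $x>-1$. If $\xi>\xi_0$ and $B<N$, then $\xi'\ge\xi_0/2$, so $|F(x')|\le\exp(-c'\eps^{-1/6})$. By \eqref{eq:jump}, $\Px F-F(x)=o(\Delta)$ at the states with $\xi>\xi_0$.

If $\xi\le\xi_0$, then $\xi^6\le\eps$, $|\xi'-\xi|\le2\eps B$, and $\xi'-\xi=-\eps(1+\xi^2B)+O(\eps^2B^2)$. Since $e^{-iq}=1$, we can write $F(x')=F(x)e^Z$ with
\[
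 Z=-\frac{iq\xi^2(B-m)}{1+m\xi^2}+\frac{q^2v_0\xi^4}2+O(\eps B^2).
\]
Both $F(x)$ and $F(x')$ are bounded, so $F(x')=F(x)(1+Z+Z^2/2)+O(|Z|^3)$. By Lemma~\ref{lem:step} and $v=v_0+O(\xi^2)$, the terms of order $\xi^4$ cancel after integration. Thus $\Px F-F(x)=O(\eps)$.

Each step decreases $x$ by at least one, so $\mu(h;j<x\le j+1)\le\mu_{j+1}(h)=O(\eps)$. The states with $1<x\le\xi_0/\eps$ therefore have total $h\mu$-mass $O(\xi_0)$. Also $\mu^{y_0}(h|F|)=o(\eps)$ by Lemma~\ref{lem:entrance}. Equation~\eqref{eq:balance} now gives $\mu_r(hF)=o(\eps)$, while $F(x)=e^{iqx}+o(1)$ on $(-1,r]$.

Every weak limit of $h\mu_r/\eps$ is thus supported on $[r-1,r]$ and has vanishing nonzero Fourier coefficients. By \eqref{eq:flux}, it is $\sqrt3/\pi$ times Lebesgue measure. Since $h\sim\sqrt{c_*/\alpha}\,e^{\kappa/\eps-\alpha x}$ on $(-1,r]$, the measure $\mu_r/\vartheta$ converges weakly to $\alpha e^{\alpha x}dx$ on $[r-1,r]$.

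Finally, the trees of $\Pi$ have total size at most $\sqrt N$ with probability tending to one. On that event, $\chi_x=1$ and $x'=x-1+o(1)$, uniformly for $x\le r$. The kernel $\Kk$ has mass at most $c_*=e^{-\alpha}$, so we may pass to the limit term by term in \eqref{eq:renewal}. Hence $\mu/\vartheta$ converges weakly to $\alpha e^{\alpha x}dx$ on $(-\infty,r]$. As $r\ge1$ was arbitrary, the proof is complete.
\end{proof}

\section{Proofs for the random graph}\label{sec:graph}

In this section $N$ is large and $n\ge e^{p\kappa N}$. Until Section~\ref{sec:final}, error terms refer to $N\to\infty$, uniformly in such $n$. We first isolate the sets that can support a small eigenvalue, then count the eigenvalues of tree components and of the giant. Proposition~\ref{prop:tree} with $r=0$ gives
\begin{equation}\label{eq:crude}
 \nu(\Gamma(t)\ge s^2)\le Ce^{-\kappa s}\qquad(s\ge0).
\end{equation}

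\subsection{Sets with small boundary}
Call a connected vertex set $S$ \emph{thin} if $|\partial S|\le N^{-1/4}|S|$. For a given $k$-set, $|\partial S|$ is binomial and independent of the internal edges. Markov's inequality for $N^{-|\partial S|}$ gives
\[
 \Pp(|\partial S|\le N^{-1/4}k)\le
 \exp\bigl(kN^{-1/4}\log N-ck(1-1/N)(1-k/n)\bigr).
\]
The expected number of $k$-vertex subtrees is at most $(n/c)(ce)^k$, and an additional internal edge costs a factor at most $ck^2/n$. Fix a small $s_0>0$ and put $M=8\kappa/\beta$. We obtain the first two of the following estimates; the third is a direct count.

\begin{enumerate}
\item[(F1)] For $k\le s_0n$, the expected number of thin $k$-sets is at most $Cne^{-\beta k/2}$. For those containing a cycle, it is at most $Ck^2e^{-\beta k/2}$. The same bounds hold after deleting at most $MN$ given vertices.
\item[(F2)] For $|t|\le MN$, the expected number of rooted thin sets inducing $t$ is at most $ne^{o(N)}\nu(t)$.
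\item[(F3)] For $k=|t|\le\sqrt n$, the expected number of pendant copies of $t$ is $(1+O(k^2/n))n\nu(t)$. Given a copy, the remaining graph $G-t$ has law $G(n-k,c/n)$, and $\rho$ is an independent uniform vertex of it.
\end{enumerate}

Call a thin set with at most $s_0n$ vertices \emph{exceptional} if it has more than $MN$ vertices, or has at least $N/2$ vertices and contains a cycle. By (F1), the expected total size of the exceptional sets is $o(n\vartheta^p)$.

The \emph{core} of $G$ is its largest subgraph of minimum degree at least two. For $c>1$, it has $(\Pp(\Cc)+o_{\Pp}(1))n$ vertices as $n\to\infty$, all but $o_{\Pp}(n)$ of them in the giant~\cite{Pittel}; in this case take $s_0<\Pp(\Cc)/3$. The following event $\Omega_n$ has probability tending to one. Every vertex set $S$ spans at most $C|S|$ edges, and every component other than the giant has at most $s_0n$ vertices. If $c>1$, the giant contains more than $2s_0n$ core vertices, and every partition of the giant into two parts larger than $s_0n$ is crossed by at least $c'n$ edges. The partition property is due to \L uczak and McDiarmid \cite[Lemma~2]{LM}. The edge bound follows from a union bound for small sets and the total edge count for large ones.

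On $\Omega_n$, a thin set containing at most half of the giant has at most $s_0n$ vertices. So does every pendant tree of the giant.

\begin{lemma}\label{lem:thin}
Let $H$ be a finite connected graph in which every vertex set $S$ spans at most $C|S|$ edges. Let $f\ge0$ vanish at some vertex. There are disjoint, mutually nonadjacent thin sets $S_i\subseteq\{f>0\}$ such that
\[
 \|f\|^2\le C'N\Dd(f)+(1+N^{-1/2})\sum_i\Gamma(S_i)\Dd_{S_i}(f),
\]
where $\Dd_S$ is the energy of the edges meeting $S$, and $C'$ depends only on $C$.
\end{lemma}
\begin{proof}
Consider the components of the sets $\{f>s\}$, $s\ge0$. Any two are either nested, or disjoint and nonadjacent. Let $S_i$ be the maximal thin members of this family, and let $s_i$ be the largest value of $f$ at an outside neighbour of $S_i$. Put $f_i=(f-s_i)\ind_{S_i}$ and $f_0=f-\sum_if_i$. Along each edge the increments of these functions have the same sign. Hence $\Dd(f_i)\le\Dd_{S_i}(f)$ and $\Dd(f_0)\le\Dd(f)$.

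Each component $S$ of $\{f_0>s\}$ is a component of $\{f>s\}$ contained in no $S_i$. It is not thin, so its degree sum is at most $CN^{1/4}|\partial S|$. Integrating over levels and applying Cauchy--Schwarz gives
\[
 \sum_y\deg(y)f_0(y)^2\le CN^{1/4}\sum_{yz}|f_0(y)^2-f_0(z)^2|
 \le CN^{1/4}\Bigl(2\Dd(f)\sum_y\deg(y)f_0(y)^2\Bigr)^{1/2}.
\]
Thus $\|f_0\|^2\le C\sqrt N\,\Dd(f)$. Now use
$\|f\|^2\le(1+N^{1/2})\|f_0\|^2+(1+N^{-1/2})\sum_i\|f_i\|^2$.
\end{proof}

\subsection{Tree components}
For an unrooted tree $T$, put $\omega(T)=c^{-1}(ce^{-c})^{|T|}/|\Aut T|$. If $|T|\le\sqrt n$, the expected number of components isomorphic to $T$ is $(1+O(|T|^2/n))n\omega(T)$. Let $\Nc_T$ count the eigenvalues of $T$ in $(0,E]$.

\begin{proposition}\label{prop:finite}
For every $c\ne1$,
\[
 \sum_T\omega(T)\Nc_T\sim\sum_T\omega(T)\ind_{\{\Nc_T=1\}}
 \sim\frac3{2\pi^2c}\,Ee^{-2\kappa/\eps}.
\]
\end{proposition}
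\begin{proof}
In this proof, a seed of $T$ is a pendant subtree that is an $N$-seed. Suppose $\Nc_T\ge1$. A component of the positive set of a corresponding eigenvector has $\Gamma\ge N^2$, and so does a component of its negative set. Some edge separates them, and each side of that edge contains a seed. Thus $T$ has two disjoint seeds.

Consider any pair of disjoint seeds, with values $x,\tilde x\in(-1,0]$ and with $j$ vertices on the path strictly between them. If $j\ge1$, they support nonadjacent test functions, so $\Nc_T\ge1$. If $j=0$, eliminating all vertices except their roots from $\Dd(f)-E\|f\|^2$ leaves the form
\[
 (f_1-f_2)^2-\frac{f_1^2}{1+x}-\frac{f_2^2}{1+\tilde x}.
\]
It has two nonpositive eigenvalues exactly when $x+\tilde x\le-1$. Call the pair \emph{active} if $j\ge1$ or $x+\tilde x\le-1$. Then $\Nc_T\ge1$ if and only if $T$ has an active pair.

Trees with a marked ordered pair $(t,\tilde t)$ and a given $j$ have total weight $c^{-1}c_*^j\nu(t)\nu(\tilde t)$. By Proposition~\ref{prop:tree}, the weight of unordered active pairs is asymptotic to
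\[
 \frac{\vartheta^2}{2c}\Biggl[(1-c_*)^2\sum_{j\ge1}c_*^j
 +\int_{-1}^0\int_{-1}^{-1-x}\alpha^2e^{\alpha(x+\tilde x)}\,d\tilde x\,dx\Biggr]
 =\frac{\alpha c_*\vartheta^2}{2c}=\frac{3Ee^{-2\kappa/\eps}}{2\pi^2c}.
\]

It remains to rule out multiple counting. Let $\ell$ be the number of vertices outside a given pair. Requiring $f=0$ at these vertices and at the two roots makes the form positive definite, so $\Nc_T\le\ell+1$. If $\ell<N$, the conditions at the two roots suffice, so $\Nc_T\le1$. In that case there is no third seed: seeds cannot be nested, so a third would lie outside the pair, and a seed has at least $N$ vertices. Finally, pairs weighted by $e^{\beta\ell/2}$ have total weight at most $C\vartheta^2\sum_je^{-ja(\beta/2)}=O(\vartheta^2)$. Pairs with $\ell\ge N$ therefore contribute $o(\vartheta^2)$, even with the factor $\ell+1$.
\end{proof}

A component with fewer than $N/2$ vertices has no eigenvalue in $(0,E]$. On $\Omega_n$, the components other than the giant thus contribute to $\Nc(E)$ only through trees of size at most $MN$ and exceptional sets. For $c>1$, their expected contribution is $o(n\vartheta)$.

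\subsection{The giant component}
Assume $c>1$. Fix a small $\zeta>0$ and put $r=\lfloor\zeta N\rfloor$. For a graph rooted at $\rho$, let $U$ be the subgraph induced by the ball of radius $r$, and define
\[
 \Rr^*=\sup_{f\ne0}\frac{f(\rho)^2}{\Dd^U(f)+N^{-3}\sum_{y\in U}f(y)^2},
\]
where $f$ is a function on $U$ and $\Dd^U$ is the energy of the edges of $U$. If a unit flow in $U$ carries $\delta_\rho$ to a probability vector $\varpi$, then summation by parts and Cauchy--Schwarz bound $\Rr^*$ by the energy of the flow plus $N^3\|\varpi\|^2$. We call this sum the cost of the flow.

In the Poisson$(c)$ tree, the \emph{backbone} consists of the vertices with infinitely many descendants. On $\Cc$, let $\Rr_l$ be the resistance in the backbone from the root to generation $l$. Then $\Rr_l\le l$ and $\Rr_l\uparrow\Rr$.

\begin{lemma}\label{lem:resistance}
In the Poisson$(c)$ tree, $\Ee[e^{3\alpha\Rr};\Cc]<\infty$. There are events $\Cc_N\subseteq\Cc$ with $\Pp(\Cc\setminus\Cc_N)\le e^{-\alpha r/3}$ for large $N$, on which $\Rr^*\le r$, and such that $\Ee[e^{3\alpha\Rr^*};\Cc_N]\le C$. Moreover, $(\Rr^*-\Rr)^+\to0$ in probability on $\Cc$.
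\end{lemma}
\begin{proof}
Given survival, the backbone is a Galton--Watson tree without leaves, in which a vertex has exactly one child with probability $c_*$. Send a unit flow into a backbone vertex $y$ from its parent. At each branching, split it equally between the first two children. Stop at the branch points reached after $j=\lceil3\log_2N\rceil$ splittings. The cost is at most
\[
 \hat\Rr_y=1+\sum_{i=0}^j4^{-i}\sum_{k=1}^{2^i}\ell_{i,k},
\]
where the segment lengths are independent and $\Pp(\ell_{i,k}>s)=e^{-\alpha s}$ for integers $s\ge0$. Since $\sum_i2^i\log\Ee\exp(4^{-i}s\ell_{0,1})<\infty$ for $0<s<\alpha$, the moments $\Ee e^{s\hat\Rr_y}$ are bounded in $N$ for these $s$. A union bound over the $2^j$ routes shows that the flow has depth greater than $r$ with probability at most $N^Ce^{-\alpha r/2}$.

On $\Cc$, average the flows into the first two backbone children of the root, and let $\Cc_N$ be the event that both have depth at most $r$. On this event, $\Rr^*\le(\hat\Rr_1+\hat\Rr_2)/4\le r$. This gives the moment bound for $\Rr^*$. Continuing the flows indefinitely gives the one for $\Rr$.

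For the last claim, use the unit current flow to generation $l$ of the backbone, with exit distribution $\varpi$, and continue with the flows above. With probability tending to one on $\Cc$, they stay in $U$ and give $\Rr^*\le\Rr_l+\sum_y\varpi(y)^2\hat\Rr_y$. Each edge on the path to $y$ carries current at least $\varpi(y)$, so $l\varpi(y)^2\le\Rr_l$. Given the first $l$ generations, the sum has mean at most $C\sqrt{\Rr_l/l}$. Let $l\to\infty$.
\end{proof}

\begin{proposition}\label{prop:upper}
For $c>1$, we have $\Ee[\Nc(E);\Omega_n]\le(1+o(1))\,n\vartheta\,\Ee[e^{\alpha\Rr};\Cc]$.
\end{proposition}
\begin{proof}
We construct a vertex set $\mathcal B$ whose size bounds the number of eigenvalues of the giant in $(0,E]$. Let $\gamma\in(0,1/4)$ be small in terms of $\zeta$. Call a pendant tree \emph{big} if $\Gamma(t)\ge(1-\gamma)^2N^2$. In this proof, seeds are $(1-\gamma)N$-seeds.

First consider a thin tree $S$ with $|S|\le MN$ and $\partial S\ne\emptyset$ that contains no big pendant tree. If $|\partial S|=1$, then $\Gamma(S)<(1-\gamma)^2N^2$. Otherwise, let $S_0$ be the union of the paths in $S$ joining distinct boundary edges, and let $\ell$ be the largest number of vertices on such a path. The rest of $S$ consists of pendant trees. Let $j\le(1-\gamma)N$ be the integer part of their largest value of $\sqrt\Gamma$, with $j=0$ if there are none.

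Write $\bar y$ for the vertex of $S_0$ nearest to $y$. The Green matrix $\mathcal G_S$ of $S$ is the sum of the matrices $\mathcal G_t$ of the pendant trees and the positive semidefinite matrix $\mathcal G_S(\bar y,\bar z)$. Two routes in parallel give $\mathcal G_S(\bar y,\bar y)\le(\ell+1)/4$. Bounding the last matrix by its trace, we get
\[
 \Gamma(S)\le(j+1)^2+|S|(\ell+1)/4.
\]
Root $S$ at one end of the longest path. By Mecke's formula and \eqref{eq:crude}, the trees with such a path and such a disjoint fringe subtree have $\nu$-weight at most $C\ell e^{-\alpha\ell-\kappa j}$. For fixed $\gamma_1>0$, (F2) therefore shows that the sets violating either of
\[
 \beta|S|\le(1+\gamma_1)\kappa N,\qquad\alpha\ell+\kappa j\le(1+\gamma_1)\kappa N
\]
have expected total size $o(n\vartheta)$. Declare them exceptional too. For the other sets, with $s=j/N$,
\[
 \frac{\Gamma(S)}{N^2}\le s^2+\frac{\kappa^2}{4\alpha\beta}(1+\gamma_1)(1+\gamma_1-s)+o(1).
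\]
By \eqref{eq:kappa}, $s^2+\kappa^2(1-s)/(4\alpha\beta)<1$ on $[0,1-\gamma]$. Taking $\gamma_1$ small, we find $\gamma_2\in(0,1/2)$ such that
\begin{equation}\label{eq:nobig}
 \Gamma(S)\le(1-\gamma_2)N^2
\end{equation}
whenever $S$ is thin and nonexceptional, has nonempty boundary and at most $s_0n$ vertices, and contains no big pendant tree. This includes sets with a cycle, since they have fewer than $N/2$ vertices.

Next consider a big pendant tree $t$ with $|t|\le MN$, attached at a core vertex $\rho$ of the giant. Define $U$ and $\Rr^*$ in $G-t$. Call $t$ \emph{safe} if
\begin{enumerate}
\item[(a)] no thin set of $G-t$ with size in $[C_2r,s_0n]$ comes within distance $2r+2$ of $\rho$;
\item[(b)] $x(t)\ge\Rr^*/(1-\zeta)$.
\end{enumerate}
We use (F3) to count the unsafe trees. The size of a ball of radius $2r+2$ has second moment at most $Cc^{4r}$. By (F1) and Cauchy--Schwarz, (a) fails at a uniform vertex with probability at most $e^{-r}$, if $C_2=C_2(c)$ is large. Take $\zeta$ so small that $C_2\zeta<1/2$ and $C_2^2\zeta<1/2$.

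Breadth-first exploration couples $U$ with the first $r$ generations of the Poisson$(c)$ tree, with error $O(Nc^{2r}/n)$. This is at most $e^{-r}$ for small $\zeta$. If $U$ is a tree and $\rho$ is in the core, two of its children have descendants in generation $r$. In the Poisson tree, a finite subtree at the root reaches that generation with probability $O(c_*^r)$. Outside an event of probability $e^{-c'r}$, a core vertex $\rho$ therefore satisfies (a) and is coupled to a tree in $\Cc_N$. By \eqref{eq:crude}, the excluded event accounts for at most $Cne^{-(1-\gamma)\kappa N-c'r}=o(n\vartheta)$ big trees in expectation, if $\gamma$ is small. The expected number of other unsafe trees is at most
\[
 (1+o(1))\,n\,\Ee\bigl[\nu\bigl(x\le\Rr^*/(1-\zeta)\bigr);\Cc_N\bigr]
 \le(1+o(1))\,n\vartheta\,\Ee[e^{\alpha\Rr/(1-\zeta)};\Cc].
\]
Here we used both parts of Proposition~\ref{prop:tree}, with uniform integrability from Lemma~\ref{lem:resistance}.

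Let $\mathcal B$ consist of all vertices of exceptional sets and the roots of all fringe seeds of unsafe trees. By Mecke's formula and \eqref{eq:crude}, pairs of seeds in one tree have $\nu$-weight $O(e^{-2(1-\gamma)\kappa N})=o(\vartheta)$. Hence
\begin{equation}\label{eq:B}
 \Ee|\mathcal B|\le(1+o(1))\,n\vartheta\,\Ee[e^{\alpha\Rr/(1-\zeta)};\Cc].
\end{equation}

Suppose that $\Omega_n$ holds and that the giant has more than $|\mathcal B|$ eigenvalues in $(0,E]$. Counting the zero eigenvalue, we find a two-dimensional space of functions vanishing on $\mathcal B$ with $\Dd(f)\le E\|f\|^2$. Let $H$ be the giant without its safe trees $t_i$. By Lemma~\ref{lem:rec}, restriction to $H$ is injective on this space, and the restrictions satisfy
\[
 q(f):=\Dd^H(f)-E\|f\|^2-\sum_if(\rho_i)^2/x(t_i)\le0.
\]
The matrix of $q$ on $H\setminus\mathcal B$ has nonpositive off-diagonal entries and two nonpositive eigenvalues. Hence there are two nonzero functions $f\ge0$ with disjoint supports and $q(f)\le0$. Indeed, choose a nonnegative first eigenvector. If the second changes sign, use its positive and negative parts; otherwise use the two eigenvectors. Choose the function whose support, together with the safe trees attached to it, contains at most half of the giant.

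Every big tree is thin and has more than $C_2r$ vertices. By (a), the balls $U_i$ are therefore disjoint and lie in $H$. By (b),
\[
 q(f)\ge\Dd^H(f)-(1-\zeta)\sum_i\Dd^{U_i}(f)-(E+N^{-3})\|f\|^2.
\]
Apply Lemma~\ref{lem:thin} in $H$, and let $S$ be one of the resulting sets. Adding to $S$ its attached safe trees gives a thin set of $G$, which has at most $s_0n$ vertices by the choice of $f$. If $S$ meets $U_i$, this enlarged set without $t_i$ is thin in $G-t_i$. Then (a) gives $\Gamma(S)\le(C_2r)^2\le\zeta N^2/2$.

If $S$ meets no ball, it is thin in $G$ and avoids $\mathcal B$. It contains no big pendant tree, since the root of every seed lies in a safe tree or in $\mathcal B$. Thus \eqref{eq:nobig} applies.

In the resulting lower bound for $q(f)$, each edge of a ball has coefficient at least $\zeta/2-o(1)$. Every other edge has coefficient at least $\gamma_2-o(1)$. Since $f$ is not constant on the connected graph $H$, we get $q(f)>0$, a contradiction. The proposition follows from \eqref{eq:B} as $\zeta\downarrow0$.
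\end{proof}

\subsection{Eigenvalue counts}\label{sec:final}

For $c>1$ we also need a lower bound. Fix $l\ge1$. If the ball of radius $l$ about $\rho$ in the core is a tree, let $\Rr_l(\rho)$ be the resistance in it from $\rho$ to its last generation. Let $X_l(E)$ count the pendant trees $t$ that are attached at such core vertices and satisfy $|t|\le(\log n)^2$ and $x(t)\le\Rr_l(\rho)$. By \eqref{eq:resistor}, the last condition is monotone in $E$.

The graph $G$ converges locally in probability to the Poisson$(c)$ tree. A core vertex with a large tree neighbourhood has two branches reaching its boundary. As the radius grows, the density of vertices with this property tends to $\Pp(\Cc)$, which is the density of the core. Core membership is thus determined locally, up to a vanishing fraction of the vertices. It follows that $n^{-1}\sum_\rho\delta_{\Rr_l(\rho)}$ converges in probability, in total variation, to the discrete measure $\Pp(\Rr_l\in\cdot\,;\Cc)$.

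For each tree counted by $X_l(E)$, take a function satisfying \eqref{eq:resistor} with $r=\Rr_l(\rho)$. Extend it harmonically in the core, with value zero from distance $l$ onwards. On every other pendant tree, give it the value at the point of attachment. The resulting \emph{test function} satisfies $\Dd(f)\le E\|f\|^2$. Two test functions have nonadjacent supports if their attachment vertices are more than $2l$ apart. By the count in (F3), applied to two trees, the expected number of closer pairs is $O_l(n\vartheta^2)$. The expected number of counted trees outside the giant is $o(n\vartheta)$ as $n\to\infty$.

\begin{proof}[Proof of Theorem~\ref{thm:tail}]
Fix a small $E$ and let $n\to\infty$. For $c>1$, the test functions and the min--max principle give
\[
 \liminf_{n\to\infty}\frac{\Ee\Nc(E)}n\ge\Ee[\nu(x\le\Rr_l);\Cc]-O_l(\vartheta^2).
\]
Divide by $\vartheta$, let $E\downarrow0$ using Proposition~\ref{prop:tree}, and then let $l\to\infty$. The resulting bound matches Proposition~\ref{prop:upper}, and $\Omega_n^c$ contributes only $o(n)$ to $\Ee\Nc(E)$. For $c<1$, use Proposition~\ref{prop:finite} and the remark after it. In both cases, the upper and lower limits of $\Ee\Nc(E)/n$ are asymptotic to $\Lambda_cE^{p/2}e^{-p\kappa/\sqrt E}$.

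For $E'>E$, weak convergence gives
\[
 \limsup_{n\to\infty}\frac{\Ee[\Nc(E)-\Nc(E/4)]}n\le\sigma((0,E])
 \le\liminf_{n\to\infty}\frac{\Ee\Nc(E')}n.
\]
Let $E'\downarrow E$. The term at $E/4$ is negligible as $E\downarrow0$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poisson}]
Define $E_z$ by $p\kappa/\sqrt{E_z}=b_n+z$. For fixed $z$, the condition $n\ge e^{p\kappa N}$ holds eventually, and
\[
 n\Lambda_cE_z^{p/2}e^{-p\kappa/\sqrt{E_z}}\longrightarrow e^{-z}.
\]
It suffices to show that the counts $\Nc(E_z)$ converge jointly to the counts in $[z,\infty)$ of a Poisson process with intensity $e^{-s}ds$.

Suppose $c<1$, and fix finitely many thresholds. By Proposition~\ref{prop:finite}, with probability tending to one, all eigenvalues below the largest threshold lie in distinct tree components of size $O(\log n)$. The expected number of ordered tuples of distinct components of such shapes $T_1,\ldots,T_j$ is $(1+o(1))\prod_in\omega(T_i)$. The joint factorial moments of the counts between thresholds therefore converge to those of the required independent Poisson variables.

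Suppose $c>1$. Distinct pendant trees attached to the core are disjoint, and deleting them does not change the core. As in (F3), ordered tuples of pendant trees of shapes $t_1,\ldots,t_j$ attached to the remaining graph have expected number $(1+o(1))\prod_in\nu(t_i)$. The remaining graph is again an Erd\H os--R\'enyi graph, with independent uniform attachment vertices. Only shapes with $x\le l$ are counted, and $n\nu(x\le l)$ is bounded. Proposition~\ref{prop:tree} and the convergence of the empirical law of $\Rr_l(\rho)$ now give convergence of all joint factorial moments. The counts $X_l(E_z)$ thus have a Poisson limit with intensity $\varrho_le^{-s}ds$, where
\[
 \varrho_l=\Ee[e^{\alpha\Rr_l};\Cc]/\Ee[e^{\alpha\Rr};\Cc]\uparrow1.
\]

With probability tending to one, the test functions at level $E_{z'}$ lie in the giant and have nonadjacent supports. These supports have total size $(\log n)^{O(1)}$, because degrees and pendant trees have size $O(\log n)$. Adding the constant function on the giant to their span increases the largest Rayleigh quotient by a factor at most $1+(\log n)^{O(1)}/n$. Hence $\Nc(E_z)\ge X_l(E_{z'})$ with probability tending to one, for each $z'>z$. Letting $z'\downarrow z$ gives the same statement for $z'=z$.

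The counts are integers, and $X_l(E_z)$ has a bounded second moment. Proposition~\ref{prop:upper} therefore gives
\begin{equation}\label{eq:agree}
 \limsup_{n\to\infty}\Pp\bigl(\Nc(E_z)\ne X_l(E_z)\bigr)\le(1-\varrho_l)e^{-z}.
\end{equation}
Let $l\to\infty$. The last assertion of the theorem follows from the remark after Proposition~\ref{prop:finite}.
\end{proof}

\section{Localization of the eigenvectors}\label{sec:loc}

The agreement of the two counts in \eqref{eq:agree} also identifies the eigenvectors.

\begin{corollary}[Localization]\label{cor:loc}
Let $c>1$ and fix $k$. For $j\le k$, let $\phi_j$ be a unit eigenvector for $\lambda_j$. For every $\delta>0$, with probability tending to one there are disjoint pendant trees $t_1,\ldots,t_k$ of the giant, each with at most $C\log n$ vertices, such that
\[
 \sum_{y\in t_j}\phi_j(y)^2\ge1-\delta\qquad(1\le j\le k).
\]
\end{corollary}
\begin{proof}
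Let $E^{(1)}\le E^{(2)}\le\cdots$ be the levels at which trees $t_1,t_2,\ldots$ enter the count $X_l$. Let $f_j$ be the unit test function of $t_j$ at level $E^{(j)}$. All limits below are in probability, as $n\to\infty$ and then $l\to\infty$. Applying \eqref{eq:agree} on fine finite grids gives $(\log n)^3(E^{(j)}-\lambda_j)\to0$. By Theorem~\ref{thm:poisson}, the gaps $(\log n)^3(\lambda_{j+1}-\lambda_j)$ converge in law to strictly positive variables.

With probability tending to one, the $f_j$ are orthonormal. Subtracting their means over the giant and orthonormalizing changes them and their energies by $O(n^{-1/3})$. We may therefore take them orthogonal to the kernel of the Laplacian. Let $P_j$ be the projection onto the span of $\phi_1,\ldots,\phi_j$. Expansion in eigenvectors gives
\[
 (\lambda_{j+1}-\lambda_j)\sum_{i\le j}\|(I-P_j)f_i\|^2
 \le\sum_{i\le j}\bigl(\Dd(f_i)-\lambda_i\bigr).
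\]
The right side is negligible compared with the gap. Induction on $j$ shows that $|\langle\phi_j,f_j\rangle|\to1$.

Outside $t_j$, the original test function satisfies $f_j(y)^2\le f_j(\rho)^2\le lE^{(j)}$. By (F3) and local convergence, the number of vertices of its support outside $t_j$ is tight for fixed $l$. Its squared mass there tends to zero. The bound on the sizes of the trees follows from (F1).
\end{proof}

\section{Conclusion}

For every fixed mean degree other than one, the lowest positive Laplacian eigenvalues of $G(n,c/n)$ converge to a Poisson process, and the spectral gap has Gumbel fluctuations on the scale $(\log n)^{-3}$. The same analysis gives the Lifshitz tail with its prefactor.

Different parts of one rare tree account for the different factors. The exponential rate accumulates along the tree, as the tilt moves from the size cost to the height cost. The power of $E$ is fixed at the tip, on the scale of $E^{-2/5}$ vertices. In the supercritical phase, the rest of the graph enters only through its resistance. The critical case $c=1$, where both costs vanish, is not covered here.

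\end{document}
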